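\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\wt}{wt}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\title{On fusion rules for fixed point subalgebras of
simple vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

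\begin{document}
\maketitle

\begin{abstract}
For an arbitrary simple vertex operator algebra $V$ and a finite automorphism
group $G$, we prove that every irreducible $V^G$-module occurs in an irreducible
twisted $V$-module, and we compute all fusion rules for $V^G$ from the twisted
intertwining operators for $V$. No rationality, cofiniteness or tensor category
structure is assumed. In particular, Tanabe's lower bound for the fusion rules
is always attained.

As an application, we prove for every simple $V$ the formula of Dijkgraaf, Vafa,
Verlinde and Verlinde for the fusion of the $V^G$-submodules of $V$.
\end{abstract}

\section{Introduction}

Suppose that a finite group $G$ acts faithfully on a simple vertex operator
algebra $V$. Since \cite{DVVV} it has been expected that the modules and the
fusion rules for the fixed point subalgebra $V^G$ can be read off from the
twisted $V$-modules. Irreducible twisted $V$-modules are completely reducible
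over $V^G$ by \cite{DY} and \cite{MT}. For constituents of untwisted modules,
Tanabe \cite[Theorem 2]{T} constructed intertwining operators for $V^G$ from
those for $V$ and obtained a lower bound for the fusion rules.

Converse results have so far required finiteness hypotheses. For regular $V^G$,
Dong, Ren and Xu \cite{DRX} showed that every irreducible $V^G$-module occurs in
a twisted module, and Zhang and Wu \cite{ZW} showed that Tanabe's bound is
attained. McRae \cite{Mc1,Mc2} described a category of $V^G$-modules containing
$V$ in terms of twisted modules, provided that it is a vertex tensor category.
Extending the work of Miyamoto \cite{Mi} on solvable groups, Riesen \cite{R}
recently proved that $V^G$ is $C_2$-cofinite if $V$ is $C_2$-cofinite and of CFT
type. Hence McRae's description holds for such $V$ \cite[Theorem 1.5]{R}.
In this paper we classify the irreducible $V^G$-modules and determine their
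fusion rules for every simple $V$.

We now describe the results. Let $\cS$ be a finite $G$-stable set of
inequivalent irreducible twisted $V$-modules. The direct sum of its members
decomposes as $\bigoplus W_{(j,\lambda)}\otimes M_{(j,\lambda)}$, where the
$W_{(j,\lambda)}$ are the irreducible modules for a semisimple algebra
$\cA_\alpha(G,\cS)$ and the $M_{(j,\lambda)}$ are irreducible $V^G$-modules.
Theorem \ref{thm:modules} says that every irreducible $V^G$-module arises in
this way. Take three such pairs $(W^i,M^i)$, coming from sets $\cS_i$, and put
\begin{equation}\label{eq:I12}
\cI_{12}=\bigoplus_{L^i\in\cS_i}I_V\binom{L^3}{L^1\ L^2}\otimes
\Hom_{V^G}(M^1,L^1)\otimes\Hom_{V^G}(M^2,L^2),
\end{equation}
where $I_V$ denotes the space of twisted intertwining operators.
Theorem \ref{thm:main} gives an isomorphism
\[
\Hom_{\cA_{\alpha_3}(G,\cS_3)}(W^3,\cI_{12})\ \simeq\
I_{V^G}\binom{M^3}{M^1\ M^2}.
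\]
For untwisted modules this map is Tanabe's injection. The automorphisms twisting
the $L^i$ need not commute, and the fusion rules may be infinite.

The main step is to show that, given an intertwining operator for $V^G$, the
correlation functions with insertions from $V$ are algebraic. Like Riesen
\cite{R}, we insert auxiliary fields and use $G$-invariant subsets of the
insertions, together with an identity from the proof of Noether's degree bound
\cite{F}. In the $C_2$-quotient considered in \cite{R}, invariant subsets yield
differential equations with constant coefficients. On a sphere with three
punctures they yield only bounds on orders of vanishing. We show that these
bounds suffice for a suitable space of auxiliary tensors. This use of vanishing
orders follows the theory of formal functions \cite{Ha}. We then adapt the
idempotents of the Galois theory of commutative rings \cite{CHR}. For
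differential fields, an analogue of Theorem \ref{thm:modules} was proved in
\cite{T2}.

The paper is arranged as follows. In Sect.~2 we recall twisted modules and
intertwining operators. In Sect.~3 we study correlation functions. In Sect.~4 we
embed $V^G$-modules in twisted modules, and in Sect.~5 we determine the fusion
rules. Sect.~6 contains the application. In the Appendix we prove the estimate
used in Sect.~3, which does not involve vertex operators.

\section{Preliminary}

For the basic theory we refer to \cite{FHL}. We fix a simple vertex operator
algebra $(V,Y,\1,\omega)$ and a finite automorphism group $G$ of order $T$. We
write $\pi=T^{-1}\sum_{g\in G}g$, and we denote by $\gamma$ the substitution
$z^r\mapsto e^{2\pi\sqrt{-1}r}z^r$.

\subsection{Twisted modules and irreducible $V^G$-modules}

Let $g\in G$. A {\it graded $g$-twisted $V$-module} is a space
$L=\bigoplus_{d\in\Z/T}L(d)$, with $L(d)=0$ for $d\ll0$, together with a linear
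map $v\mapsto Y(v,z)=\sum_{n\in\Z/T}v_nz^{-n-1}$. We require that $v_n$ has
degree $\wt v-n-1$, that $Y(\1,z)=\mathrm{id}$, that $Y(gv,z)=\gamma Y(v,z)$,
and that
\begin{gather}
(z_1-z_2)^N[Y(v,z_1),Y(v',z_2)]=0,\label{eq:loc}\\
\big((z_1-z_2)^NY(v,z_1)Y(v',z_2)w\big)\big|_{z_1=z_2+z_0}
=z_0^NY(Y(v,z_0)v',z_2)w\label{eq:ope}
\end{gather}
whenever $N\geq0$ and $v_nv'=0$ for all $n\geq N$. These two identities are
equivalent to the twisted Jacobi identity (cf. \cite{Li}). We call $L$
{\it ordinary} if each $L(d)$ is finite dimensional and $\omega_1$ acts on it as
$h+d$ for a constant $h$. Irreducible modules are understood to be ordinary, and
{\it twisted} means $g$-twisted for some $g\in G$.

Define $L\circ g$ by $Y_{L\circ g}(v,z)=Y_L(gv,z)$. Let $\cS$ be a finite set of
inequivalent irreducible twisted modules which is stable under these operations
up to isomorphism. For $L\in\cS$ choose a linear isomorphism $\phi(g,L)$ from
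$L$ to a member of $\cS$ with $\phi(g,L)Y(v,z)=Y(gv,z)\phi(g,L)$. These choices
define a semisimple algebra $\cA_\alpha(G,\cS)$ with basis $\{g\otimes e(L)\}$.
It acts on $\cL=\bigoplus_{L\in\cS}L$: the element $g\otimes e(L)$ acts as
$\phi(g,L)$ on $L$ and as zero on the other summands. Its irreducible modules
are denoted by $W_{(j,\lambda)}$, where $j$ labels a $G$-orbit in $\cS$.

\begin{theorem}[{\cite{DY}, \cite[Theorem 2]{MT}}]\label{thm:MT}
We have $\cL=\bigoplus_{(j,\lambda)}W_{(j,\lambda)}\otimes M_{(j,\lambda)}$ as a
module for $\cA_\alpha(G,\cS)\otimes V^G$, and the $M_{(j,\lambda)}$ are
nonzero, irreducible and pairwise inequivalent $V^G$-modules.
\end{theorem}

For $\cS=\{V\}$ this reads $V=\bigoplus_{\chi\in\mathrm{Irr}\,G}W_\chi\otimes
V_\chi$. In particular every irreducible $G$-module occurs in $V$.

\begin{lemma}\label{lem:sep}
There are finitely many homogeneous $a^i,b^i\in V$ such that, with
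$n_i=\wt a^i+\wt b^i-1$,
\begin{equation}\label{eq:sep}
\sum_ia^i_{n_i}(gb^i)=\sum_i(ga^i)_{n_i}b^i=\delta_{g,1}\1\qquad(g\in G).
\end{equation}
\end{lemma}
\begin{proof}
The elements of $G$ are linearly independent in $\mathrm{End}\,V$. So there are
finitely many homogeneous $b^j\in V$ and $\chi_j\in V^*$ with
$\sum_j\chi_j(gb^j)=\delta_{g,1}$. The algebra generated by the modes acts
irreducibly on $V$ with commutant $\C$. By (\ref{eq:ope}), each of its elements
agrees on a given finite set of vectors with a sum of single modes. By the
density theorem, $\chi_j(\cdot)\1$ agrees on $Gb^j$ with such a sum. Taking the
component of weight zero, we find that the first sum in (\ref{eq:sep}) is
$\delta_{g,1}\1$. Applying $g^{-1}$ gives the second.
\end{proof}

\subsection{Intertwining operators and fusion rules}

Let $N^1,N^2,N^3$ be graded $V^G$-modules. We attach them to the points
$1,0,\infty$ and set $E=N^1\otimes N^2\otimes(N^3)'$, where $(N^3)'$ is the
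graded dual. Define operators on $E$ as follows: $Y_1(v,z)$ is $Y(v,z-1)$ acting
on $N^1$, $Y_0(v,z)$ is $Y(v,z)$ acting on $N^2$, and $Y_\infty(v,z)$ is the
transpose of $Y(v,z)$ acting on $(N^3)'$. Here $v\in V^G$, and we allow all
$v\in V$ if the module at the point is a twisted $V$-module. We use the local
parameter $t$ given by
\[
z=t^T\ \mbox{ at }0,\qquad z=1+t^T\ \mbox{ at }1,\qquad
z=t^{-T}\ \mbox{ at }\infty.
\]
Each $Y_p(v,z)$ maps $E$ to $E((t))$ and satisfies (\ref{eq:loc}) and
(\ref{eq:ope}). Operators at different points commute. We write
$Y_p(v^1\otimes\cdots\otimes v^n)=Y_p(v^1,z_1)\cdots Y_p(v^n,z_n)$.

\begin{lemma}\label{lem:span}
Suppose that the module at $p$ is a twisted $V$-module, and let
$0\neq\sigma\in V^{\otimes n}$. Then the coefficients of $Y_p(\sigma)w$,
$w\in E$, span $E$.
\end{lemma}
\begin{proof}
Let $\chi\in E^*$, and let $X$ be the space of $\xi\in V^{\otimes n}$ with
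$\chi(Y_p(\xi)E)=0$. In this identity replace $w\in E$ by $Y_p(v,y)w$, multiply
by $\prod_j(y-z_j)^N$, move $Y_p(v,y)$ next to the $i$th factor and apply
(\ref{eq:ope}). The polynomial factors can be cancelled in the field
$\C((t_1))\cdots((t_n))((z_0))$. Thus $X$ is stable under the modes acting on
any one tensor factor. By the density theorem, $\sigma\in X$ implies
$\1^{\otimes n}\in X$, that is, $\chi=0$.
\end{proof}

A {\it block} is a functional $B\in E^*$ such that, for all $u\in V^G$ and
$w\in E$, the three series $B(Y_p(u,z)w)$ are the expansions of one element of
$\C[z,z^{-1},(z-1)^{-1}]$. This is a restatement of the Jacobi identity. For
ordinary modules, the formula
\[
B_f(w^1\otimes w^2\otimes w')=\langle w',f(w^1,1)w^2\rangle
\]
identifies the space $I_{V^G}\binom{N^3}{N^1\ N^2}$ of intertwining operators
with the space of blocks \cite[Proposition 4.8]{HLZ}. The dimension of this
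space is the fusion rule.

On the upper half plane $\mathbb H$ we take $\arg z$ and $\arg(z-1)$ in
$(0,\pi)$. The next definition is the duality property for twisted intertwining
operators (cf. \cite{H}, \cite{DH} and \cite[Sect.~4.1]{Gui}).

\begin{definition}\label{def:tw}{\rm
Let $L^1,L^2,L^3$ be ordinary twisted $V$-modules. Then
$I_V\binom{L^3}{L^1\ L^2}$ consists of those
$f\in I_{V^G}\binom{L^3}{L^1\ L^2}$ with the following property. For all
$v\in V$ and $w\in E$ there is a holomorphic function on $\mathbb H$ which
continues analytically along every path in $\C\setminus\{0,1\}$, and to which
$B_f(Y_p(v,z)w)$ converges near $p$ for $p=0,1,\infty$.}
\end{definition}

If the series at $0$ and $1$ have integral exponents, then this function is
single valued, hence rational. There are two consequences. First, any functional
on $E$ with the stated property is a block. Second, suppose that $L^1$ and $L^2$
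are untwisted and $L^3$ is $g$-twisted. If $g=1$, we recover the usual
intertwining operators. If $g\neq1$, then $B_f(Y_\infty(v,z)E)=0$ for an
eigenvector $v$ of $g$ with eigenvalue different from $1$, and so $f=0$ by
Lemma \ref{lem:span}.

\section{Correlation functions}

In this section we fix a block $B$ on $E$ and a set
$\cP\subset\{0,1,\infty\}$ of points at which the module is a twisted
$V$-module. We call a series {\it holonomic} if it satisfies a nonzero linear
differential equation with rational coefficients. Holonomic series form a
differential ring.

\subsection{Finiteness}

Set $R=\C G\oplus\C G$, $c=2T+1$ and $Z=\{0,\infty\}\cup\{t\mid t^{2T}=1\}$. For
a subspace $\cT\subset R^{\otimes m}$ and a nonempty
$I\subset\{1,\ldots,m\}$, let $\cT^I$ be the set of elements of $\cT$ fixed by
$G$ acting on the factors in $I$ only. For $C\geq1$, let $\Sol(C)$ be the space
of linear maps $\Phi:\cT\to\C[[t_1,\ldots,t_m]]$ with the following property.
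For all $I$, all $x\in\cT^I$ and all multi-indices $\alpha$, the series
\begin{equation}\label{eq:sol}
\partial^\alpha\Phi(x)\big|_{t_i=t\ (i\in I),\ t_j=0\ (j\notin I)}
\end{equation}
is a rational function with poles only in $Z$, each of order at most
$C+c|\alpha_I|$. Here $|\alpha_I|=\sum_{i\in I}\alpha_i$. The following is
proved in the Appendix.

\begin{proposition}\label{prop:key}
There are $m$ and $\cT\subset R^{\otimes m}$ such that:
\begin{enumerate}
\item $\cT\supset R\otimes\rho$ for some nonzero $\rho\in R^{\otimes(m-1)}$.
\item If $J_1,J_2\subset\{1,\ldots,m\}$ are disjoint and not both empty, then
$\cT$ is the sum of the $\cT^I$ for which $I$ meets exactly one of $J_1,J_2$.
\item Each $\Sol(C)$ is finite dimensional. For $\Phi\in\Sol(C)$ and $x\in\cT$,
the coefficients of $\Phi(x)$ with respect to $t_2,\ldots,t_m$ are holonomic.
\end{enumerate}
\end{proposition}

Let $w\in E$ and $p_1,\ldots,p_n\in\cP$, and let $A_1,\ldots,A_n$ be finite
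dimensional $G$-submodules of $V$. Choose even $N_{ij}=N_{ji}$ which serve as
$N$ in (\ref{eq:loc}) for all vectors of $A_i$ and $A_j$. We define a linear map
$F$ on $A_1\otimes\cdots\otimes A_n$ by
\begin{equation}\label{eq:F}
F(v^1\otimes\cdots\otimes v^n)=\prod_{i<j}(z_i-z_j)^{N_{ij}}\,
B\big(Y_{p_1}(v^1,z_1)\cdots Y_{p_n}(v^n,z_n)w\big),
\end{equation}
where $z_i$ is expressed in the local parameter $t_i$ at $p_i$. The order of the
operators is irrelevant, so $F$ takes values in
$\C[[t_1,\ldots,t_n]][(t_1\cdots t_n)^{-1}]$.

\begin{lemma}\label{lem:cluster}
Suppose that $p_i=p$ for all $i\in I$, and that $\xi$ is fixed by $G$ acting on
the factors in $I$. Let $\partial^\alpha$ be a derivative in the $z_i$,
$i\in I$. Then each coefficient of $\partial^\alpha F(\xi)|_{z_i=z\ (i\in I)}$
with respect to the $t_j$, $j\notin I$, is the expansion at $p$ of an element of
$\C[z,z^{-1},(z-1)^{-1}]$. It has poles of order at most $C+|\alpha|$ at $0$ and
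$1$, and degree at most $C-|\alpha|$ at $\infty$, where
\[
C=C_0+\sum_{i\in I,\,j\notin I}N_{ij}
\]
and $C_0$ depends only on $w$ and on the $A_i$ and $N_{ii'}$ with $i,i'\in I$.
If $N^1=V$ and $w\in\1\otimes N^2\otimes(N^3)'$, there is no pole at $1$.
\end{lemma}
\begin{proof}
Put $z_i=z+y_i$ for $i\in I$. By repeated use of (\ref{eq:ope}), the factors of
(\ref{eq:F}) which involve $I$ combine into
\begin{equation}\label{eq:cluster}
\prod_{i\in I,\,j\notin I}(z+y_i-z_j)^{N_{ij}}\sum_\beta y^\beta
Y_p(u^\beta,z).
\end{equation}
Here $\sum_\beta y^\beta u^\beta$ is
$\prod_{i<i'}(y_i-y_{i'})^{N_{ii'}}\prod_iY(v^i,y_i)\1$, taken over $I$ and
summed over the invariant tensor. Thus $u^\beta\in V^G$, and its homogeneous
components have weight $|\beta|+O(1)$. Place (\ref{eq:cluster}) to the left of
the other operators. Since $B$ is a block, each coefficient is rational, and its
expansion at a point $q$ is obtained by replacing $Y_p$ by $Y_q$.

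After this replacement, (\ref{eq:loc}) and (\ref{eq:ope}) at $q$ allow us to
move (\ref{eq:cluster}) past the other operators, so that it acts on $w$. For
homogeneous $u$, the series $Y_q(u,z)w$ has a pole of order at most
$\wt u+O(1)$ if $q=0,1$, and degree at most $-\wt u+O(1)$ if $q=\infty$. The
coefficient of $y^{\alpha-\beta}$ in the product in (\ref{eq:cluster}) is a
polynomial in $z$ of degree at most $\sum N_{ij}-|\alpha-\beta|$. This gives the
bounds. The last assertion holds because $Y(u,z-1)\1$ is regular at $1$.
\end{proof}

\begin{proposition}\label{prop:hol}
Each $F(\xi)$ is a finite sum of products $f_1(t_1)\cdots f_n(t_n)$ of holonomic
series.
\end{proposition}
\begin{proof}
By symmetry it suffices to show that the coefficients of $F(\xi)$ with respect
to $t_2,\ldots,t_n$ span a finite dimensional space of holonomic series. Let
$\xi=v\otimes\xi'$ and $p=p_1$. Choose a $G$-map $\iota_1:R\to A_1$ whose image
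contains $v$. The $G$-maps $R\to V$ separate points, so we can choose $G$-maps
$\iota_2,\ldots,\iota_m:R\to V$ with
$\sigma=(\iota_2\otimes\cdots\otimes\iota_m)\rho\neq0$. Put
$\iota=\iota_1\otimes\cdots\otimes\iota_m$. By Lemma \ref{lem:span}, $w$ is a
finite sum of coefficients of series $Y_p(\sigma)\tilde w$.

For each $\tilde w$ which occurs, form the function (\ref{eq:F}) with $\tilde w$
in place of $w$ and with $m-1$ new insertions at $p$. Denote its value on
$\iota(x)\otimes\xi'$ by $F^+(x)$, for $x\in\cT$. Take any coefficient of $F^+$
with respect to $t_2,\ldots,t_n$. This is a series in $t_1$ and the new
variables, and a fixed power of their product turns it into a power series. We
have
\[
\partial_t^k=\sum_{j\leq k}c_{jk}\,t^{\pm jT-k}\partial_z^j
\]
with constants $c_{jk}$. Hence Lemma \ref{lem:cluster} shows that this power
series belongs to $\Sol(C)$, with $C$ independent of the coefficient taken.

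We recover $F(\xi)$ by dividing the $F^+(x)$ with $\iota(x)=v\otimes\sigma$ by
the new polynomial factors and taking coefficients in the new variables. Thus
$F(\xi)$ is a finite sum of products of a Laurent polynomial in $t_1$, Laurent
series in $t_2,\ldots,t_n$, and a coefficient of some $F^+(x)$ with respect to
the new variables. Proposition \ref{prop:key}(3) now gives the assertion.
\end{proof}

\subsection{Galois idempotents}

Let $K$ be a differential domain containing $\C[z]$, with $z'=1$, whose fraction
field has field of constants $\C$. Set
\[
K_n=K^{\otimes n}[(z_i-z_j)^{-1}\mid i\neq j],
\]
where the tensor product is over $\C$ and $z_i$ is $z$ in the $i$th factor. We
use two facts. First, Taylor expansion in $z_1$ at $z_2$ is a map
$K_n\to K_{n-1}((z_1-z_2))$, and it is injective by the Wronskian criterion.
Second, if $x\in K_n$ and $\partial_1x=0$, then $x\in K_{n-1}$. Indeed, if a
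product $D$ of $k$ factors $z_1-z_j$ clears the denominators involving $z_1$,
then $x=\partial_1^k(Dx)/k!$ lies in $K\otimes K_{n-1}$.

Let $S$ be a set, whose elements we call {\it sheets}. A {\it system} is a
family of elements
\[
H\big(v^{1(s_1)}(z_1)\cdots v^{n(s_n)}(z_n)\big)\in K_n
\qquad(n\geq0,\ v^i\in V,\ s_i\in S)
\]
which is multilinear in the $v^i$, is symmetric in the insertions, and satisfies
the following conditions. Here $X$ stands for any list of further insertions.
\begin{enumerate}
\item[(a)] $H(\1^{(s)}(z)X)=H(X)$, and the Taylor expansion in $z_1$ at $z_2$ of
$H(v^{(s)}(z_1)v'^{(s)}(z_2)X)$ is $H\big((Y(v,z_1-z_2)v')^{(s)}(z_2)X\big)$.
\item[(b)] $H(u^{(s)}(z)X)$ is independent of $s$ for $u\in V^G$.
\end{enumerate}

\begin{lemma}\label{lem:galois}
For sheets $s,s'$ and $g\in G$ set
\[
(e_g^{s,s'}H)(X)=\sum_i\Res_{y'=y}(y'-y)^{n_i}
H\big((ga^i)^{(s')}(y')\,(b^i)^{(s)}(y)\,X\big).
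\]
This is independent of $y$, and $e_g^{s,s'}H$ is a system. The operators
$e_g^{s,s'}$ commute with one another, $\sum_ge^{s,s'}_gH=H$, and
\begin{equation}\label{eq:galois}
(e_g^{s,s'}H)(v^{(s)}(z)X)=(e_g^{s,s'}H)((gv)^{(s')}(z)X)\qquad(v\in V).
\end{equation}
\end{lemma}
\begin{proof}
We write $e_g=e_g^{s,s'}$, and first note a cancellation rule. Suppose that
families $H_g$, possibly depending on further variables, satisfy (a) and
$\sum_gH_g((gv)^{(s')}X)=0$ for all $v$ and $X$. Then every $H_h$ is zero. To
see this, take $v=h^{-1}a^i$, insert $b^i$ on the sheet $s'$, and apply (a) and
(\ref{eq:sep}).

The tensor $\sum_ggv\otimes ga^i$ is invariant. By (a), (b) and the injectivity
of Taylor expansion, the sum
\[
\sum_gH\big((gv)^{(s)}(z)\,(ga^i)^{(s)}(y')\,(b^i)^{(s)}(y)\,X\big)
\]
does not change when the first two insertions are moved to the sheet $s'$. Apply
$\sum_i\Res_{y'=y}(y'-y)^{n_i}$. By (\ref{eq:sep}) we obtain
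\begin{equation}\label{eq:move}
H(v^{(s)}(z)X)=\sum_g(e_gH)((gv)^{(s')}(z)X).
\end{equation}
The left side does not depend on $y$, so $\partial_ye_gH=0$ by cancellation.
Operations in disjoint sets of variables commute. Hence $e_gH$ is a system and
the operators commute. Taking $v=\1$ gives $\sum_ge_gH=H$.

Now we compute $H(v^{(s)}v'^{(s)}X)$ in two ways. We can apply (\ref{eq:move})
to each of the two insertions, or apply it to their Taylor expansion. This gives
\[
\sum_{g,h}(e_he_gH)\big((gv)^{(s')}(hv')^{(s')}X\big)
=\sum_g(e_gH)\big((gv)^{(s')}(gv')^{(s')}X\big).
\]
Cancelling twice, we get $e_he_gH=\delta_{g,h}e_gH$. Then (\ref{eq:move}) for
the system $e_gH$ is (\ref{eq:galois}).
\end{proof}

\subsection{Algebraicity}

Let $\cO$ be the ring of algebraic functions on $\mathbb H$ which continue
analytically along every path in $\C\setminus\{0,1\}$.

\begin{proposition}\label{prop:alg}
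Each $F(\xi)$ is the expansion of an element of $\cO^{\otimes n}$. The quotients
$H(\,\cdot\,;w)=F/\prod_{i<j}(z_i-z_j)^{N_{ij}}$ form a system over $\cO$ with
set of sheets $\cP$, and
\begin{enumerate}
\item[{\rm(c)}] the expansion of $H(Xv^{(p)}(z);w)$ in $z$ at $p$ is
$H(X;Y_p(v,z)w)$. If $v\in V^G$, its expansion at any $q\in\{0,1,\infty\}$ is
$H(X;Y_q(v,z)w)$.
\end{enumerate}
If $N^1=V$, $\cP=\{1\}$ and $w\in\1\otimes N^2\otimes(N^3)'$, then $\cO$ may be
replaced by the ring $\C[z^\Q]$ spanned by the rational powers of $z$.
\end{proposition}
\begin{proof}
Let $K$ be the universal Picard--Vessiot field of $\C(z)$, and let $\mathcal G$
be its differential Galois group \cite[Chapters 1 and 10]{PS}. For each
$p\in\cP$, embed the holonomic series at $p$ in $K$ over $\C(z)$. By
Proposition \ref{prop:hol}, $H$ takes values in $K_n$. Condition (a) follows
from (\ref{eq:ope}). Conditions (b) and (c) follow from (\ref{eq:F}) and the
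definition of a block.

We extend $H$ to the set of sheets $\cP\times\mathcal G$: for an insertion on
the sheet $(p,\tau)$, apply $\tau$ to the corresponding tensor factor. This is
again a system. Use Lemma \ref{lem:galois} with $s=(p,\tau)$ and $s'=(p,1)$. On
$e_gH$, applying $\tau$ to the factor of an insertion $v$ on the sheet $s'$ has
the same effect as replacing $v$ by $gv$. Hence $\tau^T$ acts trivially on each
factor of $H$. So the $f_i$ in Proposition \ref{prop:hol} can be chosen fixed by
all $\tau^T$. In a complex linear algebraic group, the subgroup generated by the
$T$th powers contains the identity component. Therefore each $f_i$ has a finite
$\mathcal G$-orbit and is algebraic.

It remains to exclude singularities at a point $z_0\in\C\setminus\{0,1\}$. Take
any embedding of the algebraic closure of $\C(z)$ into the Puiseux series in
$x=z-z_0$. Suppose first that $\xi$ is invariant in its first two factors, and
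that $p_1=p_2$. Write $F(\xi)=\sum_jF_j(z_1,z_2)k_j$ with linearly independent
functions $k_j$ of the other variables, and expand $F_j=\sum c_{r,s}x_1^rx_2^s$.
By Lemma \ref{lem:cluster}, every $\partial_1^kF_j|_{z_1=z_2}$ is regular at
$z_0$. Thus for each $l$ the finite sum
\[
\sum_rc_{r,l-r}\,r(r-1)\cdots(r-k+1)
\]
vanishes whenever $l-k\notin\Z_{\geq0}$. By polynomial interpolation,
$c_{r,l-r}\neq0$ forces $l\in\Z_{\geq0}$ and $r\in\{0,\ldots,l\}$. So $F_j$ is a
power series. For an arbitrary insertion $v$ we have
\[
H(v(z)X)=\sum_i\Res_{y'=y}(y'-y)^{n_i}\sum_gH\big((gv)(z)\,(ga^i)(y')\,
b^i(y)X\big),
\]
with the displayed insertions on one sheet. By what we have just shown, the
right side expands as a power series in $z-z_0$. Hence the $f_i$ can be chosen
in $\cO$.

In the last case of the proposition, the same argument applies to $z_0=1$. An
algebraic function which is regular on all its branches over $\C^\times$ lies in
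$\C[z^\Q]$.
\end{proof}

\section{$V^G$-modules as submodules of twisted modules}

\begin{theorem}\label{thm:modules}
Every $\Z_{\geq0}$-graded $V^G$-module $M$ embeds in a direct sum
$\bigoplus_{g\in G}L^g$, where $L^g$ is a graded $g$-twisted $V$-module. If $M$
is ordinary, the $L^g$ can be taken ordinary. Every irreducible $V^G$-module
occurs in an irreducible twisted $V$-module.
\end{theorem}

We apply Sect.~3 to $E=V\otimes M\otimes M'$, $\cP=\{1\}$ and the block
\[
B(v\otimes w\otimes w')=\langle w',Y_M(\pi v,1)w\rangle .
\]
We write $H(X;w',w)$ for $H(X;\1\otimes w\otimes w')$. This is a system over
$\C[z^\Q]$, and $H(v(z);w',w)=\langle w',Y_M(\pi v,z)w\rangle$. By (a) and the
injectivity of Taylor expansion, $H$ is invariant under the diagonal action of
$G$. For the same reason it is homogeneous of degree
$\deg w'-\deg w-\sum_i\wt v^i$ when its arguments are homogeneous.

Add a second sheet by applying $\gamma$, and use Lemma \ref{lem:galois}. We get
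$H=\sum_ge_gH$, where on $e_gH$ the substitution $\gamma$ in one variable has
the same effect as $g$ on the corresponding vector. In particular all exponents
lie in $\Z/T$.

\begin{lemma}\label{lem:order}
Fix $w$, $w'$ and a finite dimensional $G$-submodule $A\subset V$. There is a
constant $C_1$ such that, for all $n$ and all $v^1,\ldots,v^n\in A$, the order
of $H(v^1(z_1)\cdots v^n(z_n);w',w)$ at $z_i=0$ is at least $-C_1n$.
\end{lemma}
\begin{proof}
We may take $i=1$ and $v^1$ in a fixed basis of $A$. Choose $\iota$ and $\sigma$
as in the proof of Proposition \ref{prop:hol}. The vacuum is a finite sum of
coefficients of series $Y(\sigma)\tilde v$ with $\tilde v\in V$. By (c), our
function is obtained from functions with the additional insertions $\sigma$ and
$\tilde v$, by expanding the additional variables at $1$ and taking
coefficients. This does not lower the order at $z_1=0$.

So let $F^+(x)$, $x\in\cT$, be the function (\ref{eq:F}) for the tensor
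$\iota(x)\otimes v^2\otimes\cdots\otimes v^n\otimes\tilde v$. It is a Laurent
polynomial in roots of the variables. Let $x\in\cT^I$. A nonzero component of
$F^+(x)$ of degree $l$ in the variables of $I$ has a derivative
$\partial^\alpha$ whose restriction to their diagonal is a nonzero multiple of
$z^{l-|\alpha|}$. Lemma \ref{lem:cluster} gives $|l|\leq C$, where $C\geq1$ and
$C=O(n)$.

Consider a monomial whose exponents $r_1,\ldots,r_m$ in the first $m$ variables
satisfy $\max|r_i|>(2m)^{m+1}C$. There is $\theta=(2m)^jC$, $0\leq j\leq m$,
such that no $|r_i|$ lies in $(\theta,2m\theta]$. Put
\[
J_1=\{i\mid r_i>2m\theta\},\qquad J_2=\{i\mid r_i<-2m\theta\}.
\]
If $I$ meets exactly one of these sets, then $|\sum_{i\in I}r_i|>C$, and the
monomial does not occur in $F^+(\cT^I)$. By Proposition \ref{prop:key}(2) it
does not occur in $F^+(\cT)$. Thus all exponents of $z_1$ are $O(n)$.
\end{proof}

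\begin{proof}[Proof of Theorem \ref{thm:modules}]
Let $\mathcal F$ be the tensor algebra on symbols $v(n)$, linear in $v\in V$,
where $n\in\Z/T$ and $\deg v(n)=\wt v-n-1$. We write
$Y(v,z)=\sum v(n)z^{-n-1}$ and let $G$ act on $\mathcal F\otimes M$ through
$\mathcal F$. Define a pairing with $M'$ by declaring
\[
\langle w',Y(v^1,z_1)\cdots Y(v^k,z_k)w\rangle
\]
to be the expansion of $H(v^1(z_1)\cdots v^k(z_k);w',w)$ in
$|z_1|>\cdots>|z_k|$. A {\it test functional} is a map
$\ell(x)=\langle w',Dx\rangle$, where $w'$ is homogeneous and $D$ is a monomial
in homogeneous symbols. It is supported in a single degree. Let $\cJ$ be the
common kernel of the test functionals, and set $L=(\mathcal F\otimes M)/\cJ$.
This is a graded $\mathcal F$-module with a compatible $G$-action.

Define $\cJ_g$ and $L^g$ in the same way from $e_gH$. The function $e_gH$ is
computed from $H$ with two more insertions, which we may place on the far left.
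Hence $\cJ\subset\cJ_g$, and $L^g$ is a quotient of $L$.

For a test functional $\ell$ and for $N$ as in (\ref{eq:loc}), the series
$(z_1-z_2)^N\ell(Y(v,z_1)Y(v',z_2)x)$ is a Laurent polynomial in $z_1^{1/T}$ and
$z_2^{1/T}$. By the symmetry of $H$ and by (a), the identities (\ref{eq:loc})
and (\ref{eq:ope}) hold after applying $\ell$. By (c), $u(n)w=u_nw$ in $L$ for
$u\in V^G$ and $w\in M$. The main point is that the grading of $L$ is bounded
below.

\medskip\noindent{\it Step 1: $L^G$ vanishes in negative degrees.}
It is spanned by the coefficients of series $Y(\xi)w$ with
$\xi\in(V^{\otimes k})^G$. Let $\ell$ be supported in a negative degree. Then
$\ell(Y(\xi)w)$ is the expansion of an element of $K_k$, where $K=\C[z^\Q]$. Its
Taylor coefficients along the diagonal have the form $\ell(Y_M(u,z)w)$ with
$u\in V^G$, so they vanish. Hence $\ell(Y(\xi)w)=0$.

\medskip\noindent{\it Step 2: an inequality.}
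Fix $N$ which serves in (\ref{eq:loc}) for all pairs $a^i,gb^i$. Let
$x\in L(d)$, and let $\ell$ be a test functional with $\ell(x)\neq0$. Set
\[
Q_i(y',y)=(y'-y)^N\sum_g\ell\big(Y(a^i,y')Y(gb^i,y)gx\big).
\]
This is homogeneous of degree $N-\wt a^i-\wt b^i$. By (\ref{eq:ope}) and
(\ref{eq:sep}),
\[
\sum_i\Res_{z_0}z_0^{n_i-N}Q_i(y+z_0,y)=\ell(x).
\]
So some $Q_i$ contains a monomial $y'^ry^s$. Reading $Q_i$ in the given order,
we find a mode $\beta$ of $b^i$, of degree at most $s+\wt b^i$, with
$\sum_gg(\beta x)\neq0$. Reading it in the opposite order, we find $h\in G$, a
mode $\alpha$ of $a^i$ of degree at most $r+\wt a^i$, and a mode $\beta'$ of
$hb^i$, with $\ell(\beta'\alpha hx)\neq0$. Thus
\begin{equation}\label{eq:double}
\deg(\alpha hx)+\deg\sum_gg(\beta x)\leq2d+N .
\end{equation}

\noindent{\it Step 3: $L(d)=0$ for $d<-N$.}
Otherwise take a monomial $x$ of such a degree and $\ell$ with $\ell(x)\neq0$.
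By Step 1 and (\ref{eq:double}), $\deg(\alpha hx)+N\leq2(d+N)$. We repeat this
with $\alpha hx$ and $\ell\beta'$ in place of $x$ and $\ell$. After $k$ steps we
have a monomial $x_k$ and a test functional $\ell_k$ with
\[
\ell_k(x_k)\neq0,\qquad \deg x_k+N\leq2^k(d+N).
\]
The number $\ell_k(x_k)$ is a coefficient of a function $H$ with fixed $w,w'$
and with $O(k)$ insertions from a fixed finite dimensional $G$-module. By
Lemma \ref{lem:order}, the numerator (\ref{eq:F}) has all exponents at least
$-O(k)$. Expanding the denominator lowers the total degree in the variables
belonging to $x_k$ by at most $O(k^2)$. Hence $\deg x_k\geq-O(k^2)$, which is a
contradiction for large $k$.

\medskip
It follows that (\ref{eq:loc}) and (\ref{eq:ope}) hold in $L$, and so in $L^g$.
In $L^g$ we also have $Y(gv,z)=\gamma Y(v,z)$. Thus $L^g$ is a graded
$g$-twisted $V$-module. The $V^G$-homomorphism $M\to\bigoplus_gL^g$ is injective
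because $\sum_g(e_gH)(\emptyset;w',w)=\langle w',w\rangle$.

Suppose that $M$ is ordinary. By (\ref{eq:ope}), $L$ is spanned by the vectors
$v(n)w$, so $L^G$ is the image of $M$. By Step 3 and (\ref{eq:double}), a vector
$x\in L(d)$ is determined by the vectors $\sum_gg(\beta x)$ of degree between
$0$ and $2d+2N$, where $\beta$ runs over the modes of the $b^i$. Only finitely
many $\beta$ are involved, so $\dim L(d)<\infty$. Since $M$ generates $L^g$, the
operator $\omega_1$ acts on $L^g$ as required.

Finally let $M$ be irreducible. It embeds in some $L^g$, which is then generated
by any nonzero vector of $M$. The quotient of $L^g$ by a maximal proper
submodule is irreducible and contains $M$.
\end{proof}

\section{Intertwining operators for irreducible $V^G$-modules}

Let $M^1,M^2,M^3$ be arbitrary irreducible $V^G$-modules. By Theorems
\ref{thm:MT} and \ref{thm:modules}, there are finite $G$-stable sets $\cS_i$ of
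inequivalent irreducible twisted modules such that $M^i$ occurs in
$\cL_i=\bigoplus_{L\in\cS_i}L$. Then $W^i=\Hom_{V^G}(M^i,\cL_i)$ is an
irreducible module for $\cA_i=\cA_{\alpha_i}(G,\cS_i)$. Define $\cI_{12}$ by
(\ref{eq:I12}). As in \cite{T}, for $f\in I_V\binom{L^3}{L^1\ L^2}$ we set
\begin{gather*}
{}_gf(w,z)=\phi_3(g,L^3)f(\phi_1(g,L^1)^{-1}w,z)\phi_2(g,L^2)^{-1},\\
(g\otimes e(L))(f\otimes x^1\otimes x^2)=\delta_{L,L^3}\
{}_gf\otimes\phi_1(g,L^1)x^1\otimes\phi_2(g,L^2)x^2 .
\end{gather*}
This makes $\cI_{12}$ an $\cA_3$-module, and
\[
\Psi:\cI_{12}\to I_{V^G}\binom{\cL_3}{M^1\ M^2},\qquad
\Psi(f\otimes x^1\otimes x^2)=f(x^1(\cdot),z)x^2(\cdot),
\]
is an $\cA_3$-homomorphism.

\begin{lemma}\label{lem:dec}
For ordinary twisted $V$-modules $L^1,L^2,L^3$ we have
\[
I_{V^G}\binom{L^3}{L^1\ L^2}=\sum_{h,k\in G}
I_V\binom{L^3}{L^1\circ h\ \ L^2\circ k}.
\]
\end{lemma}
\begin{proof}
Let $B$ be a block and $\cP=\{0,1,\infty\}$, and let $H$ be the system of
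Proposition \ref{prop:alg}. Set
\[
H^{h,k}=e_h^{\infty,1}e_k^{\infty,0}H,\qquad
B^{h,k}(w)=H^{h,k}(\emptyset;w).
\]
Then $B=\sum_{h,k}B^{h,k}$. The operators $e_g^{s,s'}$ commute with expansions
in the other variables, so $H^{h,k}$ satisfies (c). By (\ref{eq:galois}),
\[
H^{h,k}(v^{(\infty)}(z);w)=H^{h,k}((hv)^{(1)}(z);w)
=H^{h,k}((kv)^{(0)}(z);w).
\]
This element of $\cO$ has the expansions $B^{h,k}(Y_\infty(v,z)w)$,
$B^{h,k}(Y_1(hv,z)w)$ and $B^{h,k}(Y_0(kv,z)w)$ at $\infty$, $1$ and $0$. Hence
$B^{h,k}$ satisfies Definition \ref{def:tw} for the modules $L^1\circ h$,
$L^2\circ k$ and $L^3$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $V$ be a simple vertex operator algebra and $G$ a finite automorphism group.
For all irreducible $V^G$-modules $M^1,M^2,M^3$, the map $\Psi$ is bijective and
induces an isomorphism
\[
\Hom_{\cA_3}(W^3,\cI_{12})\ \simeq\ I_{V^G}\binom{M^3}{M^1\ M^2}.
\]
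\end{theorem}
\begin{proof}
For injectivity we follow \cite[Lemma 4]{T}. Fix $L^3$, and consider the kernel
of the map
\[
\bigoplus_{L^1,L^2}I_V\binom{L^3}{L^1\ L^2}\otimes L^1\otimes L^2
\to((L^3)')^*,\qquad
f\otimes w^1\otimes w^2\mapsto B_f(w^1\otimes w^2\otimes\cdot).
\]
For an element of the kernel, the corresponding sum of the functions in
Definition \ref{def:tw} has zero expansion at $\infty$, and therefore also at
$1$ and $0$. So the kernel is stable under the modes of $V$ acting on either of
the last two tensor factors. The $L^1\otimes L^2$ are inequivalent irreducible
modules for these operators, with commutant $\C$. A nonzero kernel would thus
contain $f\otimes L^1\otimes L^2$ for some $f\neq0$, which is absurd. Evaluation
at a nonzero vector of $M^i$ embeds $\Hom_{V^G}(M^i,L^i)$ in $L^i$. Hence $\Psi$
is injective.

Next let $f\in I_{V^G}\binom{L^3}{M^1\ M^2}$ with $L^3\in\cS_3$. For $i=1,2$,
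realize $M^i$ as a direct summand of some $L^i\in\cS_i$, and extend $f$ by zero
on the complements. By Lemma \ref{lem:dec}, the extension is a sum of elements
of the spaces $I_V\binom{L^3}{L^1\circ h\ L^2\circ k}$. The modules
$L^1\circ h$ and $L^2\circ k$ are isomorphic to members of $\cS_1$ and $\cS_2$.
Restricting to $M^1$ and $M^2$, we see that $f$ lies in the image of $\Psi$.

Finally, $\Hom_{\cA_3}(W^3,\cL_3)=M^3$ by Theorem \ref{thm:MT}. Applying
$\Hom_{\cA_3}(W^3,\cdot)$ to $\Psi$ gives the stated isomorphism.
\end{proof}

Suppose that the members of the $\cS_i$ are untwisted. Evaluation at nonzero
vectors $v^{i0}\in M^i$ identifies $\cI_{12}$ with the module
$\cI_{(j_1,\lambda_1),(j_2,\lambda_2)}(v^{10},v^{20})$ of \cite{T}, and our
isomorphism becomes the map constructed there. Together with the remark after
Definition \ref{def:tw}, this gives the following.

\begin{corollary}\label{cor:T}
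The inequality of {\rm\cite[Theorem 2]{T}} is always an equality. Moreover, if
$M^1$ and $M^2$ occur in untwisted irreducible $V$-modules, then so does every
irreducible $V^G$-module $M^3$ with $I_{V^G}\binom{M^3}{M^1\ M^2}\neq0$.
\end{corollary}

\section{An application}

We write $M^1\times M^2=\sum_{M^3}\dim I_{V^G}\binom{M^3}{M^1\ M^2}M^3$, where
$M^3$ runs over all irreducible $V^G$-modules. For $\chi\in\mathrm{Irr}\,G$, we
make $W_\chi\otimes W_{(j,\lambda)}$ an $\cA_\alpha(G,\cS)$-module by letting
$g\otimes e(L)$ act as $g$ on the first factor and as itself on the second.

\begin{corollary}\label{cor:app}
For every irreducible $V^G$-module $M_{(j,\lambda)}$,
\[
V_\chi\times M_{(j,\lambda)}=\sum_\mu\dim\Hom_{\cA_\alpha(G,\cS)}
\big(W_{(j,\mu)},W_\chi\otimes W_{(j,\lambda)}\big)M_{(j,\mu)} .
\]
In particular,
\[
V_{\chi_1}\times V_{\chi_2}=\sum_{\chi_3\in\mathrm{Irr}\,G}
\dim\Hom_{\C G}(W_{\chi_3},W_{\chi_1}\otimes W_{\chi_2})V_{\chi_3}.
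\]
\end{corollary}
\begin{proof}
Let $f\in I_V\binom{L^3}{V\ L^2}$, where $L^2$ is $g$-twisted, and take
$w=\1\otimes w^2\otimes w'$ in Definition \ref{def:tw}. The function attached to
$v$ is regular at $1$. Its other branches around $0$ are the functions attached
to the $g^kv$, so they are regular at $1$ as well. Hence it is a Laurent
polynomial in $z^{1/T}$, and its expansions at $0$ and $\infty$ coincide. Thus
$f(\1,z)$ is a $V$-homomorphism $L^2\to L^3$. It determines $f$, since the value
of the function at $1$ is $B_f(v\otimes w^2\otimes w')$.

Therefore $I_V\binom{L^3}{V\ L^2}$ is spanned by $Y_{L^2}$ if $L^3=L^2$, and is
zero if the two irreducible modules are inequivalent. Take $\cS_1=\{V\}$, and
take $\cS_2=\cS_3=\cS$ large enough to contain any given orbit. Since
${}_gY_L$ is the vertex operator of the module $\phi(g,L)L$, we obtain
$\cI_{12}=W_\chi\otimes W_{(j,\lambda)}$. Now apply Theorem \ref{thm:main}.
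\end{proof}

The second formula was conjectured for rational $V$ in \cite[Section 3]{DVVV}
(cf. \cite[Section 3]{T}). It is the condition on fusion rules under which McRae
\cite{Mc1} proved that the $V_\chi$ generate a braided tensor category
equivalent to the category of $G$-modules. That conclusion therefore holds for
every simple $V$ and every finite $G$.

\section{Appendix}

We prove Proposition \ref{prop:key}. Let $d=\dim R=2T$, and note that $G$ acts
trivially on $\Lambda^dR$. Put $\varepsilon=1/(1+c|Z|)$ and
$\eta=16^{-1/\varepsilon}$. Partition the unit circle into $q\geq2$ arcs of
diameter less than $\eta$, and set $m=qTd(d+1)/2$.

An {\it arrangement} is a partition of $\{1,\ldots,m\}$ with exactly $qT$ parts
of each of the sizes $1,\ldots,d$. For a part $A$, let $\Lambda^A$ be the space
of alternating tensors in the factors of $A$. For an arrangement $\Pi$ set
\[
\cT_\Pi=\bigotimes_{A\in\Pi}\Lambda^A,\qquad
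\cT=\sum_\Pi\cT_\Pi\subset R^{\otimes m}.
\]
The space $\cT$ is stable under permutations of the factors. An arrangement with
the part $\{1\}$ gives Proposition \ref{prop:key}(1). The next lemma contains
Proposition \ref{prop:key}(2).

\begin{lemma}\label{lem:tensor}
Let $J_1,\ldots,J_q\subset\{1,\ldots,m\}$ be disjoint, with nonempty union $J$.
Then $\cT$ is the sum of the $\cT^I$ for which $I$ meets exactly one of the
$J_k$.
\end{lemma}
\begin{proof}
We first show that, for disjoint $A,A'$ with $|A'|=|A|+1$,
\begin{equation}\label{eq:shift}
\Lambda^A\otimes\Lambda^{A'}\subset\sum_{b\in A'}
\Lambda^{A\cup\{b\}}\otimes\Lambda^{A'\setminus\{b\}}.
\end{equation}
The antisymmetrizer $\Alt_{A\cup\{b\}}$ maps the left side into the $b$th
summand. Up to a nonzero scalar, this map is the raising operator of
$\mathfrak{sl}_2$ on a subspace of weight $-1$ of $\Lambda(R\otimes\C^2)$, so it
is injective. The sum $\sum_b\Alt_{A\cup\{b\}}$ of orthogonal projections
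commutes with the permutations of $A$ and of $A'$, and hence preserves the left
side. It is positive definite there, and thus surjective. This proves
(\ref{eq:shift}).

Divide the parts of an arrangement into $qT$ groups, each having one part of
every size. In a group, start with the part of size $1$. While the current part
is disjoint from $J$ and has size less than $d$, apply (\ref{eq:shift}) to it
and the part of the next size, and continue with the enlarged part. At the end
the current part either contains exactly one element of $J$, or has size $d$ and
is disjoint from $J$. So it suffices to treat $x\in\cT_\Pi$ in the following two
cases.

Suppose that $\Pi$ has a part $A$ of size $d$ which is disjoint from $J$. Choose
$b\in J$. Since $\Lambda^{d+1}R=0$, we have $x=\sum_{a\in A}(a\ b)x$, where
$(a\ b)$ is the transposition. The term $(a\ b)x$ is alternating in
$I=(A\setminus\{a\})\cup\{b\}$. So it lies in $\cT^I$, and $I\cap J=\{b\}$.

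Suppose instead that $\Pi$ has $qT$ parts each containing exactly one element of
$J$. For $T$ of these parts, the element lies in the same $J_k$. Label them
$A_g$, $g\in G$. We may assume that $x=\bigotimes_gx_g\otimes x'$ with
$x_g\in\Lambda^{A_g}$. We use Benson's identity (see \cite{F})
\[
\sum_{h\in G}\bigotimes_{g\in G}(x_g-hgx_g)\otimes x'=0,
\]
which holds because the factor with $g=h^{-1}$ vanishes. Expanding it, we
express $Tx$ as a signed sum, over the nonempty $S\subset G$, of the tensors
\[
\Big(\sum_h\bigotimes_{g\in S}hgx_g\Big)\otimes
\bigotimes_{g\notin S}x_g\otimes x'.
\]
Such a tensor lies in $\cT^I$ for $I=\bigcup_{g\in S}A_g$.
\end{proof}

\begin{lemma}\label{lem:mult}
There is a constant $\kappa$ with the following property. Let $C\geq1$, and let
$h$ be a nonzero linear map from $\cT$ to the homogeneous polynomials of degree
$k$ in $t_1,\ldots,t_m$. Suppose that for all $I$, all $x\in\cT^I$ and all $l$,
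the component of $h(x)$ of degree $l$ in $t_I=(t_i)_{i\in I}$ vanishes to order
at least $\varepsilon l-C$ where the $t_i$, $i\in I$, coincide. Then
$k\leq\kappa C$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence $(h_\nu,k_\nu,C_\nu)$ with $k_\nu/C_\nu\to\infty$.
Let $D$ be the closed unit disc, and fix a norm on $\cT$. Normalize $h_\nu$ so
that the maximum of $|h_\nu(x)(t)|$ over $\|x\|=1$ and $t\in D^m$ is $1$.

Call $t\in D^m$ {\it small for $x$} if there are $\delta>0$ and a neighborhood
of $t$ in $D^m$ on which $|h_\nu(x)|\leq e^{-\delta k_\nu}$ for all large $\nu$.
These $x$ form a subspace. Call $t$ {\it small} if it is small for all $x$. By
compactness some point is not small, and by homogeneity every interior point is
small. We also have the following.
\begin{enumerate}
\item[$(*)$] A point which is small for $x$ remains so if one coordinate is
replaced by an interior point of $D$.
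\end{enumerate}
Indeed, as a function of that coordinate, $h_\nu(x)$ is bounded on $D$ and
exponentially small on a fixed open subdisc. By the two constants theorem it is
exponentially small on each compact subset of the interior, uniformly in the
other coordinates.

Among the points which are not small, choose $t^*$ with the largest number of
interior coordinates. The set $J=\{i\mid|t_i^*|=1\}$ is nonempty. Divide it into
$J_1,\ldots,J_q$ according to the arc containing $t^*_i$. By
Lemma \ref{lem:tensor} there are a set $I$ meeting exactly one $J_k$ and a unit
vector $x\in\cT^I$ for which $t^*$ is not small. Let $h_{\nu,l}$ be the
component of $h_\nu(x)$ of degree $l$ in $t_I$. By Cauchy's inequality,
$|h_{\nu,l}|\leq1$ on $D^m$.

Replacing $t^*_I$ by $0$ increases the number of interior coordinates, so it
gives a small point. Hence there are $\delta>0$ and $0<r<1$ such that
$|h_{\nu,l}|\leq r^{-l}e^{-\delta k_\nu}$ for large $\nu$, whenever
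$t_I\in D^I$ and the other coordinates are near those of $t^*$. Define $\beta>0$
by $r^{-\beta}=e^{\delta/2}$. On this set we then have
\[
|h_{\nu,l}|\leq e^{-\delta k_\nu/2}\qquad(l\leq\beta k_\nu).
\]
Now let $l>\beta k_\nu$, and put $\tau=t^*_b$ for some $b\in I\cap J$. For large
$\nu$, the polynomial $h_{\nu,l}$ vanishes to order at least $\varepsilon l/2$
at $t_I=(\tau,\ldots,\tau)$. It is bounded by $2^l$ on the polydisc of radius
$1$ with this center. By the Schwarz lemma,
\[
|h_{\nu,l}|\leq2^l\eta^{\varepsilon l/2}=2^{-l}
\qquad\mbox{if }|t_i-\tau|<\eta\mbox{ for all }i\in I .
\]
Summing over $l$, we see that the point obtained from $t^*$ by replacing $t^*_i$
by $\tau$ for $i\in I\setminus J$ is small for $x$. By $(*)$, so is $t^*$. This
is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}(3)]
Let $0\neq\Phi\in\Sol(C)$, and let $h$ be its nonzero homogeneous part of lowest
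degree $k$. Let $x\in\cT^I$. Suppose that a derivative of order $j$ in $t_I$ of
the component of $h(x)$ of degree $l$ does not vanish on the diagonal of $I$.
Then for some $\alpha$ with $|\alpha_I|=j$, the rational function
(\ref{eq:sol}) has order exactly $l-j$ at $t=0$. It has at most $|Z|(C+cj)$
poles. Hence $l-j\leq|Z|(C+cj)$, and so $j\geq\varepsilon l-|Z|C$.
Lemma \ref{lem:mult} gives $k\leq\kappa|Z|C$. Thus $\Phi$ is determined by its
terms of degree at most $\kappa|Z|C$, and
\[
\dim\Sol(C)=O(C^m).
\]

Each operator $t^\alpha\partial_1^j$ with $|\alpha|+j\leq l$ maps $\Sol(C)$ into
$\Sol(C+cl)$. The number of these operators grows like $l^{m+1}$. So $\Phi$ is
annihilated by a nonzero operator $\sum_\beta t'^\beta D_\beta$, where
$t'=(t_2,\ldots,t_m)$ and $D_\beta\in\C[t_1,\partial_1]$. Let $\beta_0$ be the
least index, in the graded lexicographic order, with $D_{\beta_0}\neq0$. Write
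$\Phi(x)=\sum_\mu t'^\mu\Phi_\mu(t_1)$. Then
\[
D_{\beta_0}\Phi_\mu=-\sum_{\beta>\beta_0}D_\beta\Phi_{\mu+\beta_0-\beta},
\]
and all indices of $\Phi$ on the right are smaller than $\mu$. By induction,
every $\Phi_\mu$ is holonomic.
\end{proof}

\end{document}
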